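\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\un}[1]{^{\langle #1\rangle}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title{Compressive estimation of sinusoids in any dimension without frequency separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A mixture of $K$ sinusoids on a $d$-dimensional array of $N$ elements has few degrees of freedom. Fast estimators with guarantees have nevertheless required separated frequencies, frequencies on a grid, or $d=1$. In this paper, we remove all three restrictions, and we allow the noise to be arbitrary. There are three main findings. (a) An adaptive algorithm reads $K^2\,\mathrm{polylog}(N)$ elements, runs in time $K^3\,\mathrm{polylog}(N)$, and reconstructs the signal on $99\%$ of the array with an error at most $1+\epsilon$ times the norm of the noise. The constants and exponents do not depend on $d$, on the frequencies, on the gains or on the SNR. (b) The excluded $1\%$ is the source of the curse of dimensionality. Reconstruction on the whole array needs $\exp(\Omega(\min\{K,d\}))$ reads, although $K^2\,\mathrm{polylog}(N)$ suffice for each fixed $d$. (c) The guarantee in (a) holds for every tensor of small tensor-train rank. It gives relative-error tensor-train approximation from polynomially many entries, with no assumption of incoherence or good conditioning.
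\end{abstract}

\section{Introduction}
\label{sec:intro}

Ramasamy, Venkateswaran and Madhow \cite{RVM} showed that compressive measurements need not create an error floor when continuous-valued parameters are estimated. Their main example is a one-dimensional mixture of sinusoids in additive white Gaussian noise (AWGN). The number of measurements that they obtain depends on a singular value which vanishes as two frequencies merge. They list multi-dimensional sinusoids and non-Gaussian noise among the open directions. The first of these arises naturally: a path in a millimeter-wave link has two angles at each end, a delay and a Doppler shift, and is therefore a sinusoid in $d=6$ dimensions.

The usual tools scale badly with $d$. A grid search visits at least $N\ge 2^d$ frequencies. Basis mismatch also compounds: a sinusoid that is half a bin off the grid along every axis has at most a fraction $2^{-d}$ of its energy in any one DFT coefficient. If frequencies may also collide, then they are not stably determined by the data, and the quantity to be estimated is the signal itself. Can this be done at a cost polynomial in both $K$ and $d$? Can the error be kept proportional to the noise at every SNR? We show that the answer to both questions is no if every element of the array must be reconstructed, and yes if a small fraction may be left out.

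\noindent{\bf Contributions:} We prove a general result on low-rank tensors, and then specialize it to sinusoids.\\
{\it Estimation from cut rank:} Index the array by strings of $D\le 2\log_2N$ bits. Cutting the strings at any position turns a mixture of $K$ sinusoids into a matrix of rank at most $2K$. We show that this property alone permits stable estimation. Given access to the entries of $y=x+z$, where $z$ is arbitrary, one sweep through the bits produces an estimate with
\begin{equation}
\sum_{t\in\cG}|\hat x(t)-x(t)|^2\le(1+\epsilon)^2\sum_t|z(t)|^2 ,
\label{eq:goal}
\end{equation}
where $\cG$ omits at most a fraction $\gamma$ of the entries (Theorem \ref{thm:main}). The right side has no term proportional to the signal, so there is no error floor.\\
{\it Number of measurements:} For sinusoids in any dimension, the sweep uses $K^2\,\mathrm{poly}(\log N,1/\epsilon,1/\gamma)$ measurements (Theorem \ref{thm:most}). In continuous time, it gives Fourier interpolation without a frequency gap, on most of the domain, at a cost polynomial in $d$ (Corollary \ref{cor:cont}).\\
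{\it The price of the whole array:} Every estimator that reads individual elements and is stable on the whole array needs $\exp(\Omega(\min\{K,d\}))$ measurements (Theorem \ref{thm:lower}). Conversely, our sweep covers the whole array at an extra cost of $(\log N)^{O(d)}$ (Theorem \ref{thm:whole}).

The estimate is a product of small matrices that can be evaluated at any element, rather than a list of frequencies. The measurements are chosen in $D$ adaptive rounds. A design fixed in advance also achieves polynomial cost, with a weaker dependence on the noise (Theorem \ref{thm:fixed}).

\section{Related work}
\label{sec:related}

Estimation of a mixture of sinusoids without a frequency gap, from few samples and in arbitrary noise, was initiated by Chen, Kane, Price and Song \cite{CKPS}. Up to logarithmic factors, the sample complexity of polynomial-time algorithms has since been reduced to $K^4$ \cite{SSWZ}, to $K^3$ \cite{Zhang}, and to $K^2$ with running time $K^5$ (see \cite{CCSW} and the account in \cite{Zhang}). These results are one-dimensional, and they control the error on the whole interval. In higher dimensions, the algorithm of Jin, Liu and Song \cite{JLS} needs separation, and its cost is exponential in $d$. That of Huang and Kakade \cite{HK} is polynomial in $d$, but also needs separation. Algorithms such as \cite{KM,KVZ} are polynomial in $d$ for frequencies on a grid. We know of no earlier algorithm that reads individual samples, allows arbitrary frequencies, amplifies arbitrary noise by a constant, and is polynomial in $d$.

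Our estimate is a tensor train \cite{Oseledets}, also called a matrix product state. The observation that exponentials have small rank when indices are written in binary is due to Khoromskij \cite{Khoromskij}. Cross approximation \cite{OT} is the standard way to build a tensor train from a few entries. Its error bounds \cite{Savostyanov,Qin} depend on having index sets of large volume or good conditioning. Without noise, recovery on most entries follows from the algorithm of Beimel et al.\ for learning multiplicity automata \cite{BBBKV}.

The closest results with noise are of three kinds. First, sketching methods \cite{MWZ,KVV} use dense projections, which involve every entry. Among these, \cite{MWZ} attains the factor $1+\epsilon$ by enlarging the rank, as we do. Second, Bakshi et al.\ \cite{Bakshi} learn a matrix product approximation from copies of a quantum state, with additive error. Third, Liu and Moitra \cite{LM} and Golowich, Liu and Shetty \cite{GLS} learn low-rank sequence models from queries. They use spanning sets and convex programs to keep the growth of errors polynomial, and our Theorem \ref{thm:fixed} adapts this idea. What is new in Theorem \ref{thm:main} is a relative error of $1+\epsilon$ from polynomially many entries of an arbitrary tensor.

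Several ingredients are borrowed. Giving up a small part of a matrix in place of assuming incoherence appears in \cite{Kelner}. Lemma \ref{lem:cols} is a regularized form of the reweighting principle of Cohen et al.\ \cite{Cohen}, which we prove using a fixed point of the type studied in \cite{Maronna}. Lemma \ref{lem:rows} is the standard analysis of leverage score sampling \cite{DMM}. The shifting argument in Lemma \ref{lem:rank} is known in one dimension; see \cite{Ostrovskii} and the references there.

\vspace{0.075in}
\noindent{\bf Outline:} Section \ref{sec:model} describes the model and the rank property. Section \ref{sec:sampling} collects two facts about sampling a matrix. The algorithm and its analysis are in Section \ref{sec:main}. Section \ref{sec:sinusoids} gives the upper and lower bounds for sinusoids. Proofs of the supporting results are in the appendices.

\section{Compressive measurements of an array}
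\label{sec:model}

The array is $\cT=\prod_{i=1}^d\{0,\dots,n_i-1\}$, with $n_i\ge2$ and $N=\prod_in_i$. The signal and its noisy version are
\begin{equation}
x(t)=\sum_{k=1}^Kg_k\exp(\mathrm{i}\langle\omega_k,t\rangle),\qquad y=x+z,
\label{eq:model}
\end{equation}
where $g_k\in\mathbb{C}$ and $\omega_k\in\mathbb{R}^d$ are unrestricted. The noise $z$ is any function on $\cT$. It may depend on $x$, but it is fixed before the estimator makes its random choices. A measurement is the value $y(t)$ at an element chosen by the estimator. In the notation of \cite{RVM}, each row of the measurement matrix is a coordinate vector. Running times count exact arithmetic operations, square roots and random draws.

Our upper bounds use only that $x$ belongs to a space $\cV$ of functions on $\mathbb{Z}^d$ which is closed under shifts and has dimension at most $K$. They therefore also cover damped sinusoids, and the polynomially modulated sinusoids that result when frequencies merge.

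We write $\|\cdot\|$ for the Euclidean norm of a function and the Frobenius norm of a matrix, $\|\cdot\|_\cG$ for the Euclidean norm over a set $\cG$, and $\|\cdot\|_\op$ for the operator norm. The conjugate transpose of $B$ is $B^H$, and its pseudoinverse is $B^+$.

Write $t_i$ using $D_i=\lceil\log_2n_i\rceil$ bits, most significant first, and concatenate the results. This identifies $\cT$ with a subset of $\{0,1\}^D$, where $D=\sum_iD_i\le2\log_2N$. We set $x$, $y$ and $z$ to zero on the remaining strings.

\noindent{\bf Cut rank:} For $f:\{0,1\}^D\to\mathbb{C}$, let $f\un j$ be the $2^j\times2^{D-j}$ matrix with entries $f(u,v)$. Its rows are indexed by {\it prefixes} $u$ of length $j$, and its columns by {\it suffixes} $v$. The cut rank, or tensor-train rank, of $f$ is $\max_j\operatorname{rank}f\un j$.

Small rank does not prevent a few columns from carrying most of the signal. The next definition describes sampling distributions that find such columns. It is needed only for reconstruction on the whole array.

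\noindent{\bf Leverage domination:} Distributions $q_1,\dots,q_D$ on suffixes {\it $\beta$-dominate} $x$ if, for every $j$ and $v$, the $v$th diagonal entry of the orthogonal projector onto the range of $(x\un j)^H$ is at most $\beta q_j(v)$.

\begin{lemma}\label{lem:rank}
Every signal (\ref{eq:model}) has cut rank at most $2K$. It is $\beta$-dominated, with $\beta=2K\prod_i(2D_i)$, by distributions that depend only on $\cT$ and can be sampled in $O(D)$ operations.
\end{lemma}
The proof is in Appendix \ref{app:rank}.

\section{Sampling the columns and rows of a matrix}
\label{sec:sampling}

Both lemmas in this section rely on the matrix Chernoff bound \cite{Tropp}. If $X_1,\dots,X_n$ are i.i.d.\ positive semidefinite $m\times m$ matrices with mean $I$ and operator norm at most $L$, then, for $0<\kappa<1$,
\begin{equation}
\Pr\Big[\lambda_{\min}\Big(\frac1n\sum_aX_a\Big)\le1-\kappa\Big]\le m\exp\Big(-\frac{\kappa^2n}{2L}\Big).
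\label{eq:chernoff}
\end{equation}

\subsection{Columns drawn from an arbitrary distribution}
Random columns may miss a direction that occurs rarely. Once a small set of columns is discarded, however, no strong direction is missed.

\begin{lemma}\label{lem:cols}
Let $Y$ be a matrix with $m$ rows, such that $\|Y-X\|^2\le\nu$ for some $X$ of rank at most $K$. Let $q$ be a distribution on its columns, let $\Lambda>0$, and let $\gamma',\rho'\in(0,1)$. There is a diagonal $0$--$1$ matrix $G$, which retains columns of total probability at least $1-\gamma'$, with the following property. Draw
\[
r\ge\frac{16(K+\nu/\Lambda)}{\gamma'}\log\frac m{\rho'}
\]
columns independently from $q$, and let $P$ project onto the orthogonal complement of their span. Then $\|PYG\|_\op^2\le\Lambda$ with probability at least $1-\rho'$.
\end{lemma}
The proof is in Appendix \ref{app:cols}. The size of $X$ does not enter the statement.

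\subsection{Rows drawn according to leverage}
Let $p$ be a distribution on $\{1,\dots,m\}$. A {\it $p$-sampler with $s$ rows} is an $s\times m$ matrix $R$ with independent rows, each equal to $e_i^T/\sqrt{sp_i}$ with probability $p_i$.

\begin{lemma}\label{lem:rows}
Let $Q$ have $k$ orthonormal columns, and suppose that its rows satisfy $\|Q_i\|^2\le\beta p_i$. Let $R$ be a $p$-sampler with $s$ rows. Then $Q^HR^HRQ\succeq(1-\kappa)I$, except with probability $k\exp(-\kappa^2s/(2\beta))$. When this holds,
\begin{equation}
(RQ)^+R-Q^H=(Q^HR^HRQ)^{-1}Q^HR^HR(I-QQ^H).
\label{eq:ls}
\end{equation}
Moreover, every fixed matrix $B$ satisfies
\begin{equation}
\E\|RB\|^2\le\|B\|^2,\qquad
\E\|Q^HR^HR(I-QQ^H)B\|^2\le\frac\beta s\|B\|^2 .
\label{eq:moments}
\end{equation}
\end{lemma}
\begin{IEEEproof}
The first claim is (\ref{eq:chernoff}) for the matrices $Q_i^HQ_i/p_i$. Identity (\ref{eq:ls}) follows from $(RQ)^+=(Q^HR^HRQ)^{-1}Q^HR^H$. Next, $\E\|RB\|^2=\sum_{i:p_i>0}\|B_i\|^2$. Finally, put $B'=(I-QQ^H)B$. Then $Q^HR^HRB'$ is an average of $s$ independent copies of $Q_i^HB'_i/p_i$. Each copy has mean $Q^HB'=0$ and second moment at most $\beta\|B'\|^2$.
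\end{IEEEproof}

\section{Relating cut rank to estimation error}
\label{sec:main}

With access to all of $y$, we could process one bit at a time, keeping an orthonormal basis $L_j$ for a small space of functions of the first $j$ bits. We would choose $L_j$ to nearly span the columns of $y\un j$, and pass the coefficients $L_j^Hy\un j$ to the next step. These coefficients cannot be estimated from a few entries, because one unseen entry can change them by any amount.

We therefore carry a sparse matrix $A_j$ that stands in for $L_j^H$. We never claim that $A_jx\un j$ is close to $L_j^Hx\un j$. We require only that $A_j$ be consistent with $A_{j-1}$: exactly on the sampled columns, and approximately on the noise. The error at a string $t$ then splits into $D$ terms, each involving only a suffix of $t$ itself. As a result, the probabilities of the exceptional suffixes add over the $D$ cuts instead of compounding.

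\subsection{The algorithm}
The inputs are suffix distributions $q_1,\dots,q_D$ and integers $r,s$. After round $j$, the algorithm holds a matrix $S_j$ with $2^j$ columns and one nonzero entry per row, stored as a list of weighted prefixes. It also holds a small matrix $\Gamma_j$, and matrices $W_1,\dots,W_j$ with orthonormal columns. These define
\[
A_j=\Gamma_jS_j,\qquad L_j=(L_{j-1}\otimes I_2)W_j,
\]
starting from $S_0=\Gamma_0=L_0=1$. Thus $L_j$ has orthonormal columns. A tilde denotes extension by one bit: $\tilde S_j=S_{j-1}\otimes I_2$, and likewise for $\tilde\Gamma_j$, $\tilde A_j$ and $\tilde L_j$. When a matrix $B$ acts on prefixes of length $j$, we write $Bf$ for $Bf\un j$. We identify a $2^j\times2^{D-j}$ matrix with the corresponding function on $\{0,1\}^D$.

\noindent{\bf Algorithm:} For $j=1,\dots,D$, carry out three phases.

(i) {\it Measurement phase:} Draw $r$ suffixes independently from $q_j$. Read the corresponding columns of $\tilde S_jy$, and call this table $T_j$.

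(ii) {\it Basis phase:} Let $W_j$ have between $1$ and $r$ orthonormal columns, whose span contains the columns of $\tilde\Gamma_jT_j$.

(iii) {\it Thinning phase:} Let $Q_j$ have between $1$ and $2r$ orthonormal columns, whose span contains the columns of both $T_j$ and $\tilde\Gamma_j^HW_j$. Draw a sampler $R_j$ with $s$ rows, with probabilities proportional to the squared row norms of $Q_j$. Set
\[
S_j=R_j\tilde S_j,\qquad\Gamma_j=W_j^H\tilde\Gamma_jQ_j(R_jQ_j)^+ .
\]
The output is $\hat x=L_DA_Dy$. It is stored as $W_1,\dots,W_D$ together with the vector $A_Dy$, which uses only entries of $T_D$.

Householder QR factorizations provide $W_j$ and $Q_j$. The algorithm reads at most $2Drs$ entries. For $r\ge D$, it performs $O(Dsr^2)$ operations, in addition to drawing the suffixes. A value $\hat x(t)$ is a product of $D$ small matrices with a vector, and costs $O(Dr^2)$ operations.

\subsection{The error bound}
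Given $K\ge1$ and $\epsilon,\gamma,\rho\in(0,1)$, set
\begin{equation}
\lambda=\log\frac{2KD}{\epsilon\gamma\rho},\qquad
r=\Big\lceil\frac{CKD^2\lambda}{\epsilon^2\gamma\rho}\Big\rceil,\qquad
s=\Big\lceil\frac{CrD^3\lambda}{\epsilon^2\rho^2}\Big\rceil,
\label{eq:params}
\end{equation}
where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:main}
Let $y=x+z$ be functions on $\{0,1\}^D$.

(a) Suppose that $x$ has cut rank at most $K$. Let $q$ be any distribution on $\{0,1\}^D$, and let $q_j$ be its marginal on the last $D-j$ bits. Run the algorithm with the parameters (\ref{eq:params}). With probability at least $1-\rho$, there is a set $\cG$ with $q(\cG)\ge1-\gamma$ such that
\begin{equation}
\|\hat x-x\|_\cG\le(1+\epsilon)\|z\|\qquad\text{and}\qquad
\|\hat x-y\|_\cG\le(1+\epsilon)\|z\| .
\label{eq:main}
\end{equation}

(b) Suppose instead that $q_1,\dots,q_D$ $\beta$-dominate $x$, where $\beta\ge1$. Use (\ref{eq:params}) with $(K,\gamma)$ replaced by $(\beta,\rho)$. With probability at least $1-\rho$, (\ref{eq:main}) holds with $\cG=\{0,1\}^D$.
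\end{theorem}

\begin{IEEEproof}
We prove (\ref{eq:main}) with $\|z\|$ replaced by any positive $\eta\ge\|z\|$. The case $z=0$ follows by letting $\eta\downarrow0$, since the algorithm does not use $\eta$ and there are finitely many sets $\cG$. Put
\[
\tau=4/\rho,\qquad\rho'=\rho/(4D),\qquad\theta=\epsilon/(6D).
\]

\noindent{\bf Error decomposition:} Fix the matrices produced by a run, and define
\[
E_j=(I-W_jW_j^H)\tilde A_j,\qquad\Delta_j=W_j^H\tilde A_j-A_j .
\]
These are the errors of the basis phase and the thinning phase. Since $\tilde A_j=E_j+W_j\Delta_j+W_jA_j$, every function $f$ satisfies
\[
L_{j-1}A_{j-1}f=\tilde L_j\tilde A_jf=\tilde L_jE_jf+L_j\Delta_jf+L_jA_jf .
\]
Summing over $j$ gives
\begin{equation}
f=\sum_{j=1}^D\tilde L_jE_jf+L_DA_Df+\sum_{j=1}^DL_j\Delta_jf .
\label{eq:telescope}
\end{equation}
Let $\cS_j$ be the space of functions $f$ for which the columns of $f\un j$ lie in the range of $L_j$. These spaces decrease with $j$. For any $2^j\times2^{D-j}$ matrix $B_j$, the function $\tilde L_jE_jB_j$ lies in $\cS_{j-1}$. It is orthogonal to $\cS_j$, because $L_j^H\tilde L_jE_j=W_j^HE_j=0$. Hence, for all matrices $B_1,\dots,B_D$ and every vector $b$,
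\begin{equation}
\Big\|\sum_j\tilde L_jE_jB_j+L_Db\Big\|^2=\sum_j\|E_jB_j\|^2+\|b\|^2 .
\label{eq:pythagoras}
\end{equation}
In particular, orthogonality survives if we delete a different set of columns at each cut.

\noindent{\bf Size of the sampled noise:} The matrices $\tilde S_jz$ and $S_{j-1}z$ have the same entries. By (\ref{eq:moments}), $\|S_jz\|^2$ is therefore a nonnegative supermartingale, which starts at $\|z\|^2$. The maximal inequality shows that, except with probability $\rho/4$, every $j$ satisfies
\begin{equation}
\|\tilde S_jz\|^2\le\tau\eta^2 .
\label{eq:noise}
\end{equation}

\noindent{\bf Columns in round $j$:} Condition on the first $j-1$ rounds, and suppose that (\ref{eq:noise}) holds for this $j$. Let $P_j$ project onto the orthogonal complement of the range of $T_j$. We shall choose a diagonal $0$--$1$ matrix $G_j$ of good suffixes. Given $G_j$, let $\Pi_j$ project onto the range of $(x\un jG_j)^H$, and put $H_j=P_j\tilde S_jyG_j$. We claim that, except with conditional probability $\rho'$,
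\begin{equation}
\|H_j\Pi_j\|^2\le\frac{\epsilon^2\eta^2}{8D}.
\label{eq:E1}
\end{equation}

In case (a), take $G_j$ from Lemma \ref{lem:cols}, applied to $Y=\tilde S_jy$ with $\nu=\tau\eta^2$, $\gamma'=\gamma/D$ and $\Lambda=\epsilon^2\eta^2/(8DK)$. This is allowed because
\begin{equation}
r\ge16K\Big(1+\frac{8\tau D}{\epsilon^2}\Big)\frac D\gamma\log\frac{2s}{\rho'} .
\label{eq:rcond}
\end{equation}
Indeed, $\log(2s/\rho')=O(\lambda+\log C)$, so (\ref{eq:rcond}) holds for large $C$. Since $\Pi_j$ has rank at most $K$, we get $\|H_j\Pi_j\|^2\le K\Lambda$, which is (\ref{eq:E1}).

In case (b), take $G_j=I$ and write $\Pi_j=QQ^H$, where $Q$ has at most $\beta$ orthonormal columns. The suffixes drawn in this round define a $q_j$-sampler $R$ with $r$ rows. With $Y=\tilde S_jy$, we have $RY^HP_j=0$ and $(I-QQ^H)Y^H=(I-QQ^H)(\tilde S_jz)^H$. Apply Lemma \ref{lem:rows} with $\kappa=1/2$. Except with probability $\beta\exp(-r/(8\beta))\le\rho'/2$,
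\[
\|H_j\Pi_j\|=\big\|\big(Q^H-(RQ)^+R\big)Y^HP_j\big\|
\le2\big\|Q^HR^HR(I-QQ^H)(\tilde S_jz)^H\big\| .
\]
By (\ref{eq:moments}) and Markov's inequality, the square of the right side is at most $8\beta\tau\eta^2/(r\rho')$, except with probability $\rho'/2$. This gives (\ref{eq:E1}), since $r\ge64\beta\tau D/(\epsilon^2\rho')$.

In both cases, $x\un jG_j(I-\Pi_j)=0$, so $\|H_j(I-\Pi_j)\|\le\|\tilde S_jz\|$. Together with (\ref{eq:E1}), this yields $\|H_j\|^2\le2\tau\eta^2$.

\noindent{\bf Rows in round $j$:} Condition also on the suffixes drawn in round $j$, and suppose that (\ref{eq:E1}) holds. The block matrix $[\tilde S_jz\ \ H_j]$ is now fixed, and its squared norm is at most $3\tau\eta^2$. Lemma \ref{lem:rows} applies to $Q_j$ and $R_j$, with $2r$ in place of $\beta$. Our choice of $s$ satisfies
\[
s\ge16D^2r\log(2r/\rho'),\qquad s\ge48\tau r/(\rho'\theta^2).
\]
Using Markov's inequality for the second statement, we find that each of the following fails with conditional probability at most $\rho'$:
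\begin{align}
&Q_j^HR_j^HR_jQ_j\succeq\Big(1-\frac1{2D}\Big)I,\label{eq:E2}\\
&\big\|Q_j^HR_j^HR_j(I-Q_jQ_j^H)[\tilde S_jz\ \ H_j]\big\|^2\le\theta^2\eta^2/8 .\label{eq:E3}
\end{align}
Thus (\ref{eq:E1}), (\ref{eq:E2}) and (\ref{eq:E3}) hold in all rounds, except with probability $\rho/4+3D\rho'=\rho$. The rest of the proof takes place on this event.

\noindent{\bf Errors in one round:} By (\ref{eq:E2}), each round multiplies $\|\Gamma_j\|_\op^2$ by at most $(1-1/(2D))^{-1}$. Hence $\|\Gamma_j\|_\op^2\le2$ for all $j$. The choice of $Q_j$ gives $W_j^H\tilde\Gamma_j=W_j^H\tilde\Gamma_jQ_jQ_j^H$, so that
\[
\Delta_j=W_j^H\tilde\Gamma_jQ_j\big(Q_j^H-(R_jQ_j)^+R_j\big)\tilde S_j .
\]
It also gives $I-Q_jQ_j^H=(I-Q_jQ_j^H)P_j$. From (\ref{eq:ls}), (\ref{eq:E2}) and (\ref{eq:E3}), we obtain the first two bounds below, and the third follows by subtraction:
\begin{equation}
\|\Delta_jz\|\le\theta\eta,\qquad\|\Delta_jyG_j\|\le\theta\eta,\qquad\|\Delta_jxG_j\|\le2\theta\eta .
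\label{eq:delta}
\end{equation}
The choice of $W_j$ gives $(I-W_jW_j^H)\tilde\Gamma_jT_j=0$, and therefore $E_jyG_j=(I-W_jW_j^H)\tilde\Gamma_jH_j$. By (\ref{eq:E1}), $\|E_jyG_j\Pi_j\|\le\epsilon\eta/(2\sqrt D)$. Now
\[
E_jxG_j=E_jyG_j\Pi_j-E_jzG_j\Pi_j,\qquad
E_jyG_j=E_jyG_j\Pi_j+E_jzG_j(I-\Pi_j),
\]
so that
\begin{equation}
\max\big\{\|E_jxG_j\|,\ \|E_jyG_j\|\big\}\le\|E_jz\|+\frac{\epsilon\eta}{2\sqrt D}.
\label{eq:charge}
\end{equation}
In words, the signal discarded in a round is charged to the noise discarded in that round.

\noindent{\bf Summing the rounds:} Applying (\ref{eq:telescope}), (\ref{eq:pythagoras}) and (\ref{eq:delta}) to $z$ shows that the noise is charged only once:
\begin{equation}
\Big(\sum_j\|E_jz\|^2+\|A_Dz\|^2\Big)^{1/2}=\Big\|z-\sum_jL_j\Delta_jz\Big\|\le(1+D\theta)\eta .
\label{eq:budget}
\end{equation}
Let $\cG$ consist of the strings whose suffix at cut $j$ is retained by $G_j$ for every $j$. A union bound gives $q(\cG)\ge1-\gamma$ in case (a), and $\cG$ contains all strings in case (b). Since $\hat x=L_DA_Dx+L_DA_Dz$, identity (\ref{eq:telescope}) shows that $x-\hat x$ agrees on $\cG$ with
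\[
\sum_j\tilde L_jE_jxG_j-L_DA_Dz+\sum_jL_j\Delta_jxG_j .
\]
We bound the norm of this function over all strings, using (\ref{eq:pythagoras}), (\ref{eq:charge}), (\ref{eq:budget}) and (\ref{eq:delta}):
\begin{align*}
\|\hat x-x\|_\cG
&\le\Big(\sum_j\Big(\|E_jz\|+\frac{\epsilon\eta}{2\sqrt D}\Big)^2+\|A_Dz\|^2\Big)^{1/2}+2D\theta\eta\\
&\le\Big(1+D\theta+\frac\epsilon2+2D\theta\Big)\eta=(1+\epsilon)\eta .
\end{align*}
Similarly, $y-\hat x$ agrees on $\cG$ with $\sum_j\tilde L_jE_jyG_j+\sum_jL_j\Delta_jyG_j$. The same estimates bound its norm by $(1+\epsilon)\eta$.
\end{IEEEproof}

\subsection{Number of measurements}
In case (a), the number of entries read and the number of operations are
\begin{equation}
M_0=2Drs=O\Big(\frac{K^2D^8\lambda^3}{\epsilon^6\gamma^2\rho^4}\Big)
\qquad\text{and}\qquad
O\Big(\frac{K^3D^{10}\lambda^4}{\epsilon^8\gamma^3\rho^5}\Big).
\label{eq:cost}
\end{equation}
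We have not tried to optimize the exponents of $D$, $\epsilon$, $\gamma$ and $\rho$.

\noindent{\bf Remarks on model generality:}

\noindent$\bullet$ The algorithm needs an upper bound on the rank, but no information about the size of the signal or the noise. It accesses $q$ only through samples. The set $\cG$ appears only in the analysis, and the algorithm does not identify it.

\noindent$\bullet$ For an arbitrary $y$, we may take $x$ to be a best approximation of cut rank $K$. The second bound in (\ref{eq:main}) then compares a tensor train of rank $r$, built from a few entries, with the best tensor train of rank $K$.

\noindent$\bullet$ The exponent of $K$ in $M_0$ is optimal in this generality. When $D=2\log_2K$, every function on the $K^2$ strings has cut rank at most $K$.

\section{Mixtures of $K$ sinusoids in $d$ dimensions}
\label{sec:sinusoids}

\subsection{Reconstruction on most of the array}

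\begin{theorem}\label{thm:most}
Consider the model (\ref{eq:model}), with any dimension, frequencies, gains and noise. Let $\epsilon,\gamma,\rho\in(0,1)$. With the costs (\ref{eq:cost}), where $D\le2\log_2N$, the algorithm returns an estimate which, with probability at least $1-\rho$, satisfies (\ref{eq:goal}) on a set $\cG\subseteq\cT$ of at least $(1-\gamma)N$ elements.
\end{theorem}
\begin{IEEEproof}
By Lemma \ref{lem:rank}, Theorem \ref{thm:main}(a) applies with rank $2K$ and with $q$ uniform on $\cT$. Entries outside $\cT$ are known to be zero and need no measurement.
\end{IEEEproof}

\noindent{\bf Remarks:}

\noindent$\bullet$ The factor $1+\epsilon$ cannot be replaced by a constant below $1$ for small $\gamma$ and $\rho$. The data $y=0$ arise both from $x=z=0$ and from a single sinusoid with $z=-x$.

\noindent$\bullet$ If a bound $|x(t)|\le a$ is known, we can project each $\hat x(t)$ onto the disk of radius $a$. The mean squared error over the whole array is then at most $(1+\epsilon)^2\|z\|^2/N+4\gamma a^2$.

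In the model of \cite{RVM}, each measurement is corrupted by fresh AWGN. Additional measurements then drive down the error.

\begin{corollary}\label{cor:awgn}
Suppose that each measurement at $t$ returns $x(t)+z(t)$ plus independent $\mathcal{CN}(0,\sigma^2)$ noise. Let $M_0$ be the measurement bound in Theorem \ref{thm:most}, and let $M$ be a multiple of $M_0$. Using at most $M$ measurements, we obtain, with probability at least $1-2\rho$,
\[
\frac{\|\hat x-x\|_\cG}{\sqrt N}\le(1+\epsilon)\bigg[\frac{\|z\|}{\sqrt N}+\sigma\sqrt{\frac{M_0}M}\bigg(1+\sqrt{\frac{\log(1/\rho)}N}\bigg)\bigg]
\]
on a set of at least $(1-\gamma)N$ elements.
\end{corollary}
\begin{IEEEproof}
Average $M/M_0$ measurements the first time that an element is requested, and store the result. This is equivalent to adding a field $\sigma\sqrt{M_0/M}\,\xi$ to $z$ in advance, where $\xi\sim\mathcal{CN}(0,I_N)$. Gaussian concentration gives $\Pr[\|\xi\|>\sqrt N+u]\le\exp(-u^2)$. Apply Theorem \ref{thm:most} conditionally on $\xi$.
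\end{IEEEproof}

For $z=0$, the mean squared error decays as $\sigma^2/M$ at every SNR. This is the dependence on $M$ predicted by the effective SNR interpretation of \cite{RVM}, although our coefficient is quadratic in $K$.

The continuous-time problem of \cite{CKPS} reduces to Theorem \ref{thm:most} in every dimension.

\begin{corollary}\label{cor:cont}
Let $x$ have the form (\ref{eq:model}) on $[0,1]^d$, with $\|\omega_k\|_\infty\le F$, and let $z\in L^2([0,1]^d)$. Let $\delta,\gamma\in(0,1)$. There is an algorithm that samples $x+z$ at
$K^2\,\mathrm{poly}\big(d,1/\gamma,\log(K(F+2)/\delta)\big)$
points, runs in time $K^3$ times such a polynomial, and with probability at least $0.9$ achieves
\[
\|\hat x-x\|_{L^2(\cG)}\le7\big(\|z\|_{L^2}+\delta\|x\|_{L^2}\big)
\]
on a set $\cG$ of volume at least $1-\gamma$.
\end{corollary}
The proof is in Appendix \ref{app:cont}.

\subsection{Reconstruction on the whole array}

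For planar arrays, and in any other fixed dimension, the exceptional set can be removed cheaply.

\begin{theorem}\label{thm:whole}
In the setting of Theorem \ref{thm:most}, let $\beta=2K\prod_i(2\lceil\log_2n_i\rceil)$. With the costs (\ref{eq:cost}) evaluated at $(\beta,\rho)$ in place of $(K,\gamma)$, the algorithm achieves $\|\hat x-x\|\le(1+\epsilon)\|z\|$ with probability at least $1-\rho$. For fixed $d$, $\epsilon$ and $\rho$, and $K\le N$, it uses $K^2\,\mathrm{polylog}(N)$ measurements and $K^3\,\mathrm{polylog}(N)$ operations.
\end{theorem}
\begin{IEEEproof}
Apply Theorem \ref{thm:main}(b) with the distributions of Lemma \ref{lem:rank}.
\end{IEEEproof}

The factor $\beta$ grows exponentially with $d$. No algorithm can avoid such growth, because a mixture of sinusoids can hide nearly all of its energy near one of the $2^d$ corners of the array.

\begin{theorem}\label{thm:lower}
Let $m=\min\{d,\lfloor(K-1)/20\rfloor\}\ge1$, and let the side lengths $n_i\ge2$ be arbitrary. Consider any randomized adaptive estimator that reads at most $M$ elements, with no limit on computation. There are a signal (\ref{eq:model}) and a noise with $\|z\|^2\le3^{-m}\|x\|^2$ such that
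\[
\Pr\big[\|\hat x-x\|\le\|x\|/2\big]\le(M+25)\exp(-m/18).
\]
\end{theorem}
The proof is in Appendix \ref{app:lower}. It follows that even the weak guarantee $\|\hat x-x\|\le\frac14(3^{m/2}\|z\|+\|x\|)$ costs $\exp(\Omega(m))$ measurements. This lower bound concerns measurements of individual elements, and does not apply to dense projections.

\subsection{A design fixed in advance}

Adaptivity is not needed for polynomial cost. We state the result for general cut rank, writing $t_j$ for the $j$th bit of a string $t$. Let $r=\lceil2KD/\gamma\rceil$, and draw $t^1,\dots,t^r$ independently from $q$. Read $y$ at the strings $(t^a_{<j},b,t^{a'}_{>j})$ for all $j$, $a$, $a'$ and $b\in\{0,1\}$. There are at most $2Dr^2$ such strings.

To estimate $x(t)$, put $c_0=(1,0,\dots,0)$. Choose $c_1,\dots,c_D\in\mathbb{C}^r$, subject to $\|c_j\|_1\le K$, to minimize
\begin{equation}
\max_{j,a'}\Big|\sum_ac_{j-1,a}\,y(t^a_{<j},t_j,t^{a'}_{>j})-\sum_ac_{j,a}\,y(t^a_{\le j},t^{a'}_{>j})\Big| .
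\label{eq:program}
\end{equation}
This is a second-order cone program of polynomial size. Output $\hat x(t)=\sum_ac_{D,a}\,y(t^a)$.

\begin{theorem}\label{thm:fixed}
Suppose that $x$ has cut rank at most $K$, and let $\eta$ be the largest value of $|z|$ on the strings read. With probability at least $1-\gamma$ over the design and an independent $t\sim q$, we have $|\hat x(t)-x(t)|\le5DK^2\eta$.
\end{theorem}
The proof is in Appendix \ref{app:fixed}. In AWGN, repeating each measurement makes $\eta$ as small as desired.

\section{Conclusions and Future Work}
\label{sec:conclusions}

A mixture of sinusoids can be estimated in any dimension, without separation and in arbitrary noise, at a cost polynomial in $K$ and $\log N$. The error on all but a small fraction of the array is essentially no larger than the noise. The remaining fraction is inexpensive to cover in fixed dimension, and exponentially expensive in general. The first of these conclusions depends only on cut rank, so it applies to tensor-train approximation well beyond sinusoids.

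Three questions remain open. The first is whether the structure of sinusoids allows an efficient algorithm whose number of measurements is nearly linear in $K$ and polynomial in $d$. The second is whether a design fixed in advance can achieve constant noise amplification in polynomial time. The third is whether the estimate can be converted efficiently into a sum of $\mathrm{poly}(K,\log N)$ sinusoids.

\appendices

\section{Proof of Lemma \ref{lem:rank}}
\label{app:rank}

Fix a cut $j\ge1$. Suppose that bit $j$ belongs to coordinate $i$, and that $b<D_i$ bits of this coordinate remain in the suffix. Every row of $x\un j$ vanishes outside the box
\[
B=\{0,\dots,2^b-1\}\times\prod_{l>i}\{0,\dots,n_l-1\}.
\]
Let $B'$ be the part of $B$ whose first coordinate is less than $n_i\bmod2^b$, and let $B''=B\setminus B'$. Let $\cV'$ be the restriction of $\cV$ to points whose first $i-1$ coordinates are zero. This space is closed under shifts and has dimension at most $K$.

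Fixing a prefix amounts to shifting $x$. Each row of $x\un j$ is therefore a member of $\cV'$, multiplied by the indicator of $B$, of $B'$, or of the empty set. All rows lie in the orthogonal sum $\cV'|_{B'}\oplus\cV'|_{B''}$, so the rank is at most $2K$.

Now let $U$ be a nonempty box among $B'$ and $B''$, and let $v\in U$. Let $h_l$ be the distance from $v_l$ to the nearer end of the corresponding side of $U$, and put $J=\prod_l\{0,\dots,h_l\}$. The projector onto $\cV'|_J$ has trace at most $K$. Hence there is a point $a\in J$ such that $|f(a)|^2\le(K/|J|)\|f\|_J^2$ for all $f\in\cV'$. Since $v-a+J\subseteq U$, shifting gives
\[
|f(v)|^2\le Kw(v)\|f\|_U^2,\qquad w(v)=\prod_l2^{-\lfloor\log_2(h_l+1)\rfloor}\ge\frac1{|J|}.
\]
The $v$th diagonal entry of the projector onto a subspace is the maximum of $|f(v)|^2/\|f\|^2$ over that subspace. For the row space of $x\un j$, and hence also for its complex conjugate, it is thus at most $Kw(v)$.

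Along coordinate $l$, the factor in $w$ is constant on at most $2D_l$ intervals, and sums to at most $1$ on each of them. So $\sum_{v\in U}w(v)\le\prod_l(2D_l)$, and we can sample in proportion to $w$ in $O(D)$ operations. Let $q_j$ choose one of the nonempty boxes uniformly, and then a point of that box in proportion to $w$. Then $Kw(v)\le\beta q_j(v)$, as required.

\section{Proof of Lemma \ref{lem:cols}}
\label{app:cols}

Discard the columns with $q(v)=0$. For the others, put $b_v=Y_v/\sqrt{q(v)}$, where $Y_v$ is column $v$. Let $L=(K+\nu/\Lambda)/\gamma'\ge1$. For $\Sigma\succ0$, define
\[
w_v(\Sigma)=\frac{L}{\max\{L,\ b_v^H\Sigma^{-1}b_v\}},\qquad
\Phi(\Sigma)=\Lambda I+\sum_vq(v)w_v(\Sigma)b_vb_v^H .
\]
The map $\Phi$ is continuous and monotone in the positive semidefinite order. Its values lie between $\Lambda I$ and $\Lambda I+YY^H$. Its iterates from $\Lambda I$ therefore increase to a fixed point $\Sigma$. Write $w_v=w_v(\Sigma)$, and let $G$ retain the columns with $w_v=1$.

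Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $\Sigma-\Lambda I$. They are bounded by those of $YY^H$, so $\sum_{l>K}\mu_l\le\nu$. Whenever $w_v<1$, we have $w_vb_v^H\Sigma^{-1}b_v=L$. Consequently,
\[
L\sum_{v:w_v<1}q(v)\le\operatorname{tr}\big(\Sigma^{-1}(\Sigma-\Lambda I)\big)=\sum_l\frac{\mu_l}{\mu_l+\Lambda}\le K+\frac\nu\Lambda .
\]
The discarded columns thus have probability at most $\gamma'$.

For $v\sim q$, the matrix $\Sigma^{-1/2}(\Lambda I+w_vb_vb_v^H)\Sigma^{-1/2}$ has mean $I$ and operator norm at most $1+L\le2L$. By (\ref{eq:chernoff}) with $\kappa=1/2$, the sampled columns satisfy
\[
\Lambda I+\frac1r\sum_{a=1}^rw_{v_a}b_{v_a}b_{v_a}^H\succeq\frac12\Sigma\succeq\frac12\big(\Lambda I+YGY^H\big),
\]
except with probability $m\exp(-r/(16L))\le\rho'$. Multiplying on both sides by $P$ removes the sum and leaves $PYGY^HP\preceq\Lambda P$.

\section{Proof of Corollary \ref{cor:cont}}
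\label{app:cont}

All function norms in this appendix are $L^2$ norms. We use the following bound from \cite{CKPS}: a sum $f$ of $K$ sinusoids on $[0,1]$ satisfies $\sup|f|^2\le C_K\|f\|^2$, where $C_K=O(K^4\log^3(2K))$ does not depend on the frequencies.

Consider differentiation $\partial$ on the span of at most $K$ sinusoids with frequencies in $[-F,F]$. The quadratic form of $\partial+\partial^H$ is $|f(1)|^2-|f(0)|^2$. This operator is a difference of two positive operators of rank one and norm at most $C_K$, so its Frobenius norm is at most $\sqrt2C_K$. In a Schur basis, $\partial$ is an imaginary diagonal matrix of operator norm at most $F$, plus a strictly triangular matrix $U$ with $U+U^H=\partial+\partial^H$. Hence $\|\partial\|_\op\le F+C_K$. Applying this on lines parallel to the axes gives $\|\nabla x\|\le\sqrt d(F+C_K)\|x\|$.

Divide the cube into $n^d$ equal cells, where $n=2+\lceil\sqrt d(F+C_K)/\delta\rceil$. Let $\bar x$ equal the average of $x$ on each cell. As a function of the cell index, $\bar x$ has the form (\ref{eq:model}). The Poincar\'e inequality on each cell gives $\|x-\bar x\|\le\|\nabla x\|/(\pi n)\le\delta\|x\|$.

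Assign to each cell an independent uniform point inside it, generated when it is first needed. Let the discrete data be the values of $x+z$ at these points. Their mean squared difference from $\bar x$ has expectation $\|x+z-\bar x\|^2\le(\|z\|+\delta\|x\|)^2$. It exceeds $25$ times this bound with probability at most $1/25$.

Apply Theorem \ref{thm:most} with $\epsilon=1/5$ and $\rho=1/25$, and extend $\hat x$ as a constant on each cell. With probability at least $23/25$, the error on the good cells is at most $6(\|z\|+\delta\|x\|)+\delta\|x\|$. The costs follow from (\ref{eq:cost}) with $D=d\lceil\log_2n\rceil$.

\section{Proof of Theorem \ref{thm:lower}}
\label{app:lower}

For a corner $c\in\{0,1\}^m$, define
\[
u_c(t)=\frac1m\sum_{i=1}^m\Big|\frac{t_i}{n_i-1}-c_i\Big|,\qquad
x_c(t)=\sin^{20m}\Big(\frac{\pi u_c(t)}2\Big),\qquad
B_c=\{t:u_c(t)>2/3\}.
\]
The function $u_c$ is affine on $\cT$, so $x_c$ is a sum of at most $20m+1\le K$ sinusoids. Let $z_c=-x_c$ outside $B_c$, and $z_c=0$ on $B_c$.

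Each summand in $u_c$ is at least $3/4$ for at least a quarter of the values of $t_i$. Thus
\[
\|x_c\|^2\ge N4^{-m}\sin^{40m}(3\pi/8),\qquad\|z_c\|^2\le N\sin^{40m}(\pi/3).
\]
Since $4(\sin(\pi/3)/\sin(3\pi/8))^{40}<0.31$, we have $\|z_c\|^2\le3^{-m}\|x_c\|^2$.

Let $c$ be uniform. For a fixed $t$, the summands in $u_c(t)$ are independent, lie in $[0,1]$, and have mean $1/2$. Hoeffding's inequality gives
\begin{equation}
\Pr_c[t\in B_c]\le\exp(-m/18).
\label{eq:hoeffding}
\end{equation}
Fix the random choices of the estimator, and let $\hat x_0$ be its output on the data $y=0$. The data $x_c+z_c$ vanish outside $B_c$. By (\ref{eq:hoeffding}), the estimator reads only zeros from these data, and outputs $\hat x_0$, except with probability $M\exp(-m/18)$.

Suppose that $\|\hat x_0-x_c\|\le\|x_c\|/2$. Then $0<\|\hat x_0\|\le\frac32\|x_c\|$, and
\[
\|\hat x_0\|_{B_c}\ge\Big(\sqrt{2/3}-\frac12\Big)\|x_c\|\ge\frac15\|\hat x_0\| .
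\]
By (\ref{eq:hoeffding}), $\E_c\|\hat x_0\|^2_{B_c}\le\exp(-m/18)\|\hat x_0\|^2$. The supposition therefore has probability at most $25\exp(-m/18)$. Adding the two probabilities, and averaging over the choices of the estimator, shows that the stated bound holds for some $c$.

\section{Proof of Theorem \ref{thm:fixed}}
\label{app:fixed}

Consider $r+1$ exchangeable vectors in a space of dimension at most $K$. Among them, choose a basis of their span that has maximum volume, breaking ties uniformly. By Cramer's rule, every one of the vectors is a combination of this basis with coefficients of modulus at most $1$. A specified vector belongs to the basis with probability at most $K/(r+1)$.

Apply this at every cut, to the rows and to the columns of $x\un j$ indexed by $t,t^1,\dots,t^r$. Except with probability $2DK/(r+1)\le\gamma$, each row $x(t_{\le j},\cdot)$ and each column $x(\cdot,t_{>j})$ is a combination of the sampled ones, with coefficients of $\ell_1$ norm at most $K$.

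The row coefficients make (\ref{eq:program}) vanish when $y$ is replaced by $x$. The optimal value is therefore at most $2K\eta$. For an optimal solution, every difference in (\ref{eq:program}), with $y$ replaced by $x$, is at most $4K\eta$ in modulus. Put $\phi_j=\sum_ac_{j,a}\,x(t^a_{\le j},t_{>j})$. The column coefficients then give $|\phi_{j-1}-\phi_j|\le4K^2\eta$. Since $\phi_0=x(t)$ and $|\phi_D-\hat x(t)|\le K\eta$, the error is at most $4DK^2\eta+K\eta\le5DK^2\eta$.

\end{document}
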